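\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\res}{Res}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\metric}{\mathbf{g}}
\newcommand{\fermi}{\mathcal{F}}
\newcommand{\dbar}{\bar{\partial}}
\renewcommand{\qed}{\hfill\textbf{q.e.d.}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Coefficients}[Lemma]{Coefficients}
\newtheorem{Matching}[Lemma]{Matching condition}

\begin{document}
\title{A proof of absolute continuity for periodic surfaces\\
and perforated planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
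\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main result}

The spectrum of a periodic elliptic operator is a union of bands.
If a band collapses to a point, this point is an eigenvalue of infinite
multiplicity. If no band collapses, the spectrum is absolutely
continuous. Thomas \cite{Th} excluded collapsed bands for periodic
Schr\"odinger operators in Euclidean space. In two dimensions his theorem
has been extended to very general coefficients, but only for the simplest
topologies. To our knowledge the question has remained open even for the
Dirichlet Laplacian outside a periodic array of smooth obstacles of
general shape, and for the Laplacian on a general triply periodic surface.
In this article we settle it for every topology.

Let $M$ be a compact connected Lipschitz surface. It may have a boundary
and need not be orientable. We call a finite complex Borel measure $\mu$ on
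a compact surface \emph{admissible}, if there are $C,\delta>0$ with
$|\mu|(B(x,r))\leq Cr^{\delta}$ for all discs in the charts of a finite
atlas. Densities in $L^p$ with $p>1$ are admissible, and so are such
densities on Lipschitz curves.

\begin{Coefficients}\label{coefficients}
We are given on $M$
\begin{description}
\item[(i)] a measurable Riemannian metric $\metric$ and a measurable weight
$\varrho$, both bounded and uniformly positive in the charts,
\item[(ii)] a real admissible measure $\mu$,
\item[(iii)] a real one--form $A$, such that $A$ and its exterior
derivative in the interior of $M$ belong to $L^p$ for some $p>2$,
\item[(iv)] a possibly empty set $\Sigma\subset\partial M$, which consists
of boundary circles and finitely many disjoint closed arcs.
\end{description}
\end{Coefficients}

Let $\hat M\to M$ be a connected normal covering with group $G$. We lift
the coefficients to $\hat M$. Let $H$ be the self--adjoint operator in
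$L^2(\hat M,\varrho\,d\vol_\metric)$ defined by the form
$$\int_{\hat M}|du-iAu|_\metric^2\,d\vol_\metric+\int_{\hat M}|u|^2d\mu$$
on those $u\in W^{1,2}(\hat M)$ which vanish over $\Sigma$. Thus $\Sigma$
carries the Dirichlet condition, and the part of $\mu$ on the rest of the
boundary is a Robin coefficient.

\begin{Theorem}\label{main}
If $G$ is infinite and abelian, then the spectrum of $H$ is purely
absolutely continuous. In particular, $H$ has no eigenvalues.
\end{Theorem}

\begin{Corollary}\label{planar}
Let $\Omega\subset\R^2$ be a connected open set with Lipschitz boundary,
invariant under a lattice $G$ of rank one or two, with $\bar\Omega/G$
compact. Let $V_0$ on $\Omega$ and $\sigma$ on $\partial\Omega$ be real,
periodic and locally in $L^p$ with $p>1$. Then $-\Delta+V_0$ has purely
absolutely continuous spectrum, both with the Dirichlet condition and with
the condition $\partial_nu+\sigma u=0$. The same is true if $\Delta$ is
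replaced by $\dv a\nabla$ and $\partial_n$ by the conormal derivative, for
any smooth periodic uniformly positive symmetric matrix $a$ on $\R^2$.
\end{Corollary}

\begin{Corollary}\label{surfaces}
The Laplacian of every infinite connected abelian covering of a closed
Riemannian surface has purely absolutely continuous spectrum. This includes
the abelian coverings of closed hyperbolic surfaces and all connected
triply periodic surfaces in $\R^3$ with compact quotient.
\end{Corollary}

Let us compare this with earlier work; the survey \cite{Ku} contains more
references. For the plane, magnetic potentials were treated in \cite{BS},
variable metrics in \cite{Mo,KL}, and potentials on curves in \cite{BSS}.
Simply connected periodic strips were treated in \cite{SW,SS,ShSu}. In
these cases $M$, or its double, is a torus. Some of this literature allows
rougher magnetic potentials or conductivities than we do. A doubly periodic
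domain with $h$ holes per cell leads to a double of genus $h+1$, where no
conformal flattening exists. The method of Friedlander \cite{Fr1,Fr2} needs
no flattening, but it requires a mirror symmetry. The recent preprint
\cite{Ge} concerns generic coefficients on Euclidean space.
Theorem~\ref{main} assumes neither symmetry nor genericity.

Two hypotheses of the theorem cannot be dropped. On manifolds of higher
dimension there are abelian coverings whose Laplacian has eigenvalues
\cite{KOS}. Moreover, the Landau Hamiltonian shows that $A$ itself has to be
periodic, and not only $dA$.

\subsection{A transformation of the spectral problem}

A \emph{Floquet solution} at energy $\lambda$ is a weak solution
$u\in W^{1,2}_{\rm loc}(\hat M)$ of $Hu=\lambda u$, including the boundary
conditions, such that $u\circ\gamma=\chi(\gamma)u$ for a character
$\chi:G\to\C^\ast$. We call $\chi$ its \emph{multiplier}. The multipliers
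of the non--trivial Floquet solutions form the \emph{complex Fermi
variety} $\fermi_\lambda$. We pass through three problems.

\begin{description}
\item[1. The spectrum.] We want to exclude eigenvalues and singular
continuous spectrum of $H$.
\item[2. The Fermi variety.] Following Thomas, it suffices to show that
$\fermi_\lambda$ contains no complex line $\kappa\mapsto\chi_0e^{i\kappa\nu}$,
where $\chi_0$ is unitary and $\nu:G\to\Z$ is surjective.
\item[3. Closed Riemann surfaces.] Reflections remove the boundary, and
isothermal coordinates remove the metric. The energy becomes a part of the
potential.
\end{description}

For the third problem let $X$ be a compact connected Riemann surface, and
let $\tilde X$ be its universal covering with group $\Lambda$. For a
measure $V$ and a real one--form $A$ on $X$ we consider the conformally
invariant equation which reads in each holomorphic chart
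\begin{equation}\label{equation}
(\nabla-iA)^2u=uV,\qquad u\in W^{1,2}_{\rm loc}(\tilde X).
\end{equation}

\begin{Theorem}\label{core}
Let $V$ be a complex admissible measure on $X$. Let $A\in L^q$ for some
$q>2$, and let $dA$ be an admissible measure. Then for every unitary
character $\chi_0$ of $\Lambda$ and every non--zero homomorphism
$\nu:\Lambda\to\R$ there exists $\kappa\in\C$, such that \eqref{equation}
has no non--trivial solution with multiplier $\chi_0e^{i\kappa\nu}$.
\end{Theorem}

\subsection{The solution of the transformed problem}

The starting point is the way in which Schmidt \cite[Section~2.2]{Sch}
controls the complex Fermi curve of a Dirac operator on a torus near
infinity. He conjugates the two components of a spinor by a holomorphic and
an anti--holomorphic exponential. A large complex quasi--momentum then
becomes a unitary character in a compact set, and the potential, which now
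oscillates, disappears in the limit. Where compactness fails at finitely
many points, he blows up these points and obtains finitely many linear
conditions there \cite[Section~3.4]{Sch}. We use both ideas for a different
purpose. No result of \cite{Sch} is needed.

We write $\nu$ as the real part of the periods of a holomorphic one--form
$\omega=df$. For a solution which grows like $e^{t\re f}$, the two
components of $du$ divided by $e^{tf}$ and $e^{t\bar f}$ have unitary
multipliers. They are holomorphic and anti--holomorphic up to errors which
are negligible for large $t$. On a torus such forms vanish for every
non--trivial multiplier, and the proof ends here. In genus $g>1$ there are
$2g-2$ free parameters, and $\omega$ has $2g-2$ zeroes. Three further steps
are needed.

\begin{description}
\item[Blowing up.] At a zero of $\omega$ the rescaled solutions converge to
a harmonic function, which decays in all valleys of $\re f$. This gives one
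linear condition for each zero, counted with multiplicity. The potential
$V$ does not enter these conditions.
\item[Positivity.] The residue theorem turns these conditions into
orthogonality with respect to a positive definite Hermitian form.
\item[Recurrence.] This orthogonality would be contradictory if the
multipliers and phases had the values they take at $t=0$. They return close
to these values for arbitrarily large $t$. An argument with Pl\"ucker
coordinates handles the different scales produced by multiple zeroes.
\end{description}

Holomorphic phases with critical points were used in inverse problems by
Bukhgeim \cite{Bu}, and on Riemann surfaces by Guillarmou and Tzou
\cite{GT}. There the phase is single--valued and can be chosen with simple
critical points. Here it is dictated by the covering. The passage to
isothermal coordinates is taken from \cite{Mo,KL,SS}.

Section~\ref{bloch} reduces Theorem~\ref{main} to Theorem~\ref{core}.
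Section~\ref{forms} contains the finite--dimensional part of the argument,
and Section~\ref{infinity} the blowing up. The proofs of the main results
are completed in Section~\ref{conclusion}.

\section{The Bloch theory}\label{bloch}

\subsection{Admissible measures}

\begin{Lemma}\label{trace}
For an admissible measure $\mu$ on a compact Lipschitz surface there exists
$s\in(1,2)$ with
$$\|\varphi\|_{L^2(|\mu|)}\leq C\|\varphi\|_{W^{1,s}}.$$
Moreover, $\int|\varphi|^2d|\mu|\leq\varepsilon\|d\varphi\|_2^2+
C_\varepsilon\|\varphi\|_2^2$ for every $\varepsilon>0$.
\end{Lemma}

\begin{proof}
The trace theorem of Adams \cite[Theorem~7.2.2]{AH} states the following
for $1<s<2$. A compactly supported measure on $\R^2$ with
$|\mu|(B(x,r))\leq Cr^{2(2/s-1)}$ admits a bounded trace
$W^{1,s}(\R^2)\to L^2(|\mu|)$. We may assume $\delta\leq1$ and take
$s=4/(2+\delta)$. In boundary charts we extend $\varphi$ by reflection.
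This proves the first claim. If $\varphi$ is supported in a disc of radius
$r$, then H\"older's inequality gives
$\|\varphi\|_{W^{1,s}}\leq Cr^{2/s-1}\|\varphi\|_{W^{1,2}}$. A fine
partition of unity now yields the second claim.
\end{proof}

Integrals of Sobolev functions against $\mu$ always refer to this trace.
Since $|A|^2d\vol_\metric$ is admissible as well, the form of $H$ is closed
and bounded from below.

\subsection{The Fermi variety}

The group $G$ is a quotient of $\pi_1(M)$ and therefore finitely generated.
Since it is infinite, $G=\Z\times G'$. Let $\nu:G\to\Z$ be the projection.

\begin{Lemma}\label{thomas}
Assume that for every $\lambda\in\R$ and every unitary character $\chi_0$
of $G$ there exists $\kappa\in\C$ with
$\chi_0e^{i\kappa\nu}\notin\fermi_\lambda$. Then $H$ has purely absolutely
continuous spectrum.
\end{Lemma}

\begin{proof}
This is the argument of Thomas. The Fourier transform on $G$ represents $H$
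as the direct integral of its realizations on functions with multiplier
$\chi_0e^{i\kappa\nu}$. Here $\kappa\in[0,2\pi]$, and $\chi_0$ runs through
the unitary characters of $G'$. Fix $\chi_0$. A partition of unity provides
a real Lipschitz function $\xi$ on $\hat M$ with
$\xi\circ\gamma=\xi+\nu(\gamma)$. After the substitution
$u=e^{i\kappa\xi}w$ the forms have a fixed domain and are polynomials in
$\kappa$. By Lemma~\ref{trace} they define a holomorphic family $H(\kappa)$,
$\kappa\in\C$, of type~(B) with compact resolvent, which is self--adjoint
for real $\kappa$ \cite[Chapter~VII, \S4]{Ka}. The number $\lambda$ is an
eigenvalue of $H(\kappa)$ if and only if
$\chi_0e^{i\kappa\nu}\in\fermi_\lambda$.

For real $\kappa$ there is a real analytic orthonormal basis of
eigenfunctions with real analytic eigenvalues. If one of these eigenvalues
were a constant $\lambda$, the analytic Fredholm theorem would show that
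$\lambda$ is an eigenvalue for all $\kappa\in\C$. This is excluded. A direct
integral over an interval with non--constant analytic eigenvalues has purely
absolutely continuous spectrum \cite[Theorem~XIII.86]{RS}. This property
survives the integration over $\chi_0$.
\end{proof}

\subsection{The reduction to closed Riemann surfaces}

\begin{Proposition}\label{reduction}
For every $\lambda\in\R$ there exist $X$, $V$ and $A$ as in
Theorem~\ref{core}, and a homomorphism $\phi:\Lambda\to G$ whose image has
finite index, with the following property. If $\chi\in\fermi_\lambda$, then
\eqref{equation} has a non--trivial solution with multiplier $\chi\circ\phi$.
\end{Proposition}

\begin{proof}
{\bf 1. Reflections.} Let $\Sigma'$ be the closure of
$\partial M\setminus\Sigma$. On $M\times\{\pm1\}^2$ we identify
\begin{align*}
(x,\epsilon_1,\epsilon_2)&\sim(x,-\epsilon_1,\epsilon_2)&&\text{for }x\in\Sigma,\\
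(x,\epsilon_1,\epsilon_2)&\sim(x,\epsilon_1,-\epsilon_2)&&\text{for }x\in\Sigma'.
\end{align*}
The quotient $Y$ is a closed Lipschitz surface. Indeed, at a boundary point
two half discs are glued. The exceptions are the finitely many points of
$\Sigma\cap\Sigma'$, where four half discs are glued cyclically. There we
obtain a bi--Lipschitz chart by halving the angles.

We pull back $\metric$ and $A$ to $Y$. The exterior derivative of the new
one--form has no contribution on the seams. This is clear for smooth forms
in a half disc, because the tangential component of the reflected form is
continuous. The general case follows by approximation. Let $V$ be the sum
of the four copies of $\mu-\lambda\varrho\,d\vol_\metric$. It is admissible.

We extend a Floquet solution $u$ to the copies as $\epsilon_1u$. Since $u$
vanishes over $\Sigma$, this extension is locally in $W^{1,2}$. Testing it
against $\varphi$ is the same as testing $u$ against
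$\sum\epsilon_1\varphi(\cdot,\epsilon_1,\epsilon_2)$, which vanishes over
$\Sigma$. Hence the extension is a weak solution with potential $V$.

Let $X$ be a component of $Y$, or its orientation covering if that component
is not orientable. Every component of $Y$ contains a copy of $M$. Therefore
the image of the induced homomorphism $\phi:\Lambda\to G$ has index at most
two. The lifted solution is non--trivial and has multiplier $\chi\circ\phi$.

\smallskip\noindent
{\bf 2. Isothermal coordinates.} The measurable Riemann mapping theorem
provides quasiconformal charts in which $\metric$ is conformal to the
Euclidean metric. They make $X$ a Riemann surface. We use three standard
properties of quasiconformal maps \cite[Chapters~3 and~5]{AIM}. They
preserve $W^{1,2}_{\rm loc}$, they are locally H\"older continuous together
with their inverses, and their derivatives are locally in $L^r$ for some
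$r>2$.

By the first property the weak equation becomes \eqref{equation}. The
identity $\int A\wedge d\varphi=\int\varphi\,dA$ is preserved as well. By
the second property the measures $V$ and $dA$ remain admissible, with a
smaller $\delta$. Finally, if $F$ is the change of charts, then for $2<q<p$
$$\int|F^\ast A|^q\leq\Big(\int|A\circ F|^p|DF|^2\Big)^{q/p}
\Big(\int|DF|^{q(p-2)/(p-q)}\Big)^{1-q/p}.$$
The first factor is finite, because $|DF|^2$ is bounded by a multiple of the
Jacobian. By the third property the second factor is finite for $q$ close
to $2$.
\end{proof}

\section{Holomorphic forms with unitary multipliers}\label{forms}

From now on we are in the situation of Theorem~\ref{core}. Since $\nu\neq0$,
the genus $g$ of $X$ is positive. Norms refer to a fixed smooth conformal
metric. We decrease $q>2$, such that the dual exponent $q'$ is not smaller
than the exponent $s$ of Lemma~\ref{trace} for the measure $|V|+|dA|$.

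\subsection{Normalizations}\label{normalizations}

By the Hodge decomposition there are a real harmonic one--form $a$ and a
complex function $\psi\in W^{1,q}(X)$ with $i(A-a)^{0,1}=\dbar\psi$.
Multiplication of $u$ by $e^{-i\int a}$ replaces $A$ by $A-a$, and replaces
$\chi_0$ by another unitary character. Hence we may assume
\begin{equation}\label{gauge}
iA^{0,1}=\dbar\psi .
\end{equation}
The function $\psi$ is continuous.

There is a unique holomorphic one--form $\omega\neq0$ on $X$ whose periods
have real part $\nu$. Let $f$ be a primitive of $\omega$ on $\tilde X$, so
that
$$f\circ\gamma=f+\nu(\gamma)+i\vartheta(\gamma)\qquad\text{for }\gamma\in\Lambda.$$
A non--zero holomorphic form cannot have purely imaginary periods.
Therefore $\nu$ and $\vartheta$ are linearly independent, and only countably
many $(\kappa_0,t)\in\R^2$ satisfy $\chi_0e^{i\kappa_0\nu-it\vartheta}=1$. We
fix $\kappa_0$ such that with $\chi=\chi_0e^{i\kappa_0\nu}$ the characters
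\begin{equation}\label{nontrivial}
\chi_t=\chi e^{-it\vartheta}\quad\text{are non--trivial for all }t\in\R.
\end{equation}
We shall find $t>0$ for which no non--trivial solution has the multiplier
$\chi e^{t\nu}$. This is Theorem~\ref{core} with $\kappa=\kappa_0-it$.

For a unitary character $\rho$ of $\Lambda$ let $\Omega(\rho)$ be the space
of holomorphic one--forms on $\tilde X$ with multiplier $\rho$. The absolute
value of such a form is a function on $X$.

\begin{Lemma}\label{bundle}
For non--trivial unitary characters $\rho$ the following holds.
\begin{description}
\item[(i)] The space $\Omega(\rho)$ has dimension $g-1$ and depends real
analytically on $\rho$.
\item[(ii)] The operator $\dbar:L^q\to W^{-1,q}$ on $(1,0)$--forms with
multiplier $\rho$ has a right inverse, whose norm is locally bounded with
respect to $\rho$.
\item[(iii)] If $\alpha\in\Omega(\rho)$ and $\alpha/\omega$ is holomorphic,
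then $\alpha=0$.
\end{description}
\end{Lemma}

\begin{proof}
A holomorphic function with unitary multiplier is constant by the maximum
principle. It vanishes if the multiplier is non--trivial. This proves (iii).
By Serre duality it also shows that the elliptic operator $\dbar$ in (ii) is
surjective. By the Riemann--Roch theorem its index is $g-1$. We write
$\rho=\exp(i\oint a)$ with a real harmonic form $a$, which depends locally
analytically on $\rho$. Multiplication by $e^{-i\int a}$ transforms $\dbar$
into the operator $\dbar+ia^{0,1}\wedge$ on $X$. This is an analytic family
of surjective Fredholm operators, which implies (i) and (ii).
\end{proof}

\subsection{The jets at the zeroes}

Let $p_1,\ldots,p_L\in\tilde X$ be lifts of the different zeroes of
$\omega$, and put $\theta_l=\im f(p_l)$. Near $p_l$ we fix a coordinate $z$
with
$$f=f(p_l)+z^{n_l},\qquad n_l\geq2,\qquad\sum_l(n_l-1)=2g-2.$$
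Let $J\simeq\C^{2g-2}$ be the space of vectors $x=(x_{l,b})$ with
$1\leq l\leq L$ and $1\leq b\leq n_l-1$. For $g=1$ this is the zero space.
If a holomorphic form $\alpha$ has near $p_l$ the expansion
$\sum_{b\geq1}\alpha_{l,b}z^{b-1}dz$, we define its \emph{jet} by
$$\jmath_t\alpha=\big(e^{it\theta_l}\alpha_{l,b}\big)\in J.$$
By Lemma~\ref{bundle} and \eqref{nontrivial} the spaces
$$E(t)=\jmath_t\,\Omega(\chi_t)\subset J$$
have dimension $g-1$ and depend real analytically on $t\in\R$. On $J$ we
introduce a scaling, a bilinear form and a Hermitian form:
\begin{gather*}
(S_tx)_{l,b}=t^{-b/n_l}x_{l,b},\qquad
\langle x,y\rangle=\sum_{l,b}\frac{x_{l,b}\,y_{l,n_l-b}}{n_l},\\
(x,y)=\sum_{l,b}c_{l,b}\,x_{l,b}\,\bar y_{l,b}\quad\text{with}\quad
c_{l,b}=\frac{e^{2\re\psi(p_l)}\,\Gamma(b/n_l)}{n_l\,\Gamma(1-b/n_l)}>0.
\end{gather*}

\begin{Lemma}\label{residue}
For $t>0$, $x\in S_tE(-t)$ and $\beta\in\Omega(\bar\chi_{-t})$ we have
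$\langle x,S_t\jmath_t\beta\rangle=0$.
\end{Lemma}

\begin{proof}
Write $x=S_t\jmath_{-t}\alpha$ with $\alpha\in\Omega(\chi_{-t})$. Then
$\alpha\beta/\omega$ is a meromorphic one--form on $X$. Its residue at the
$l$--th zero is $n_l^{-1}\sum_b\alpha_{l,b}\beta_{l,n_l-b}$. The phases of
the two jets cancel, and the two scalings produce the factor $t^{-1}$. Hence
$\langle x,S_t\jmath_t\beta\rangle=t^{-1}\sum\res(\alpha\beta/\omega)=0$.
\end{proof}

\subsection{Recurrence}

\begin{Proposition}\label{recurrence}
There exists a sequence $t_j\to\infty$ with the following properties.
\begin{description}
\item[(i)] Both sequences $\chi_{t_j}$ and $\chi_{-t_j}$ converge to
non--trivial characters.
\item[(ii)] The spaces $S_{t_j}E(\pm t_j)$ converge to $(g-1)$--dimensional
subspaces $E^\pm$ of $J$.
\item[(iii)] No non--zero vector of $E^+$ is orthogonal to $E^-$ with
respect to $(\cdot,\cdot)$.
\end{description}
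\end{Proposition}

\begin{proof}
{\bf 1.} The exterior power $\bigwedge^{g-1}J$ is the orthogonal sum of
finitely many subspaces, on which $S_t$ acts as multiplication by $t^{-w}$.
We call the exponents $w$ weights. Consider the Pl\"ucker line
$\bigwedge^{g-1}E(t)$. By analyticity, its component of a given weight
vanishes either for all $t\in\R$ or only on a discrete set. Let $w_0$ be the
smallest weight for which the second case occurs.

Near $t=0$ we choose an analytic generator $\pi(t)$ of the Pl\"ucker line.
Its component $\pi_0(t)$ of weight $w_0$ has an expansion
$t^k\pi_\ast+O(t^{k+1})$ with $k\geq0$ and $\pi_\ast\neq0$. Therefore
$$\big(\pi_0(\tau),\pi_0(-\tau)\big)
=(-1)^k\tau^{2k}(\pi_\ast,\pi_\ast)+O(\tau^{2k+1}).$$
We fix a small $\tau>0$ for which this number is not zero.

\smallskip\noindent
{\bf 2.} A one--parameter subgroup of a compact torus returns arbitrarily
close to the identity at arbitrarily large times. Hence there is a sequence
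$t_j\to\infty$ with
$$e^{i(t_j-\tau)\vartheta(\gamma)}\to1\quad\text{for all }\gamma\in\Lambda,
\qquad e^{i(t_j-\tau)\theta_l}\to1\quad\text{for }l=1,\ldots,L.$$
Then $\chi_{\pm t_j}\to\chi_{\pm\tau}$, which proves (i). By
Lemma~\ref{bundle} also $E(\pm t_j)\to E(\pm\tau)$. So the Pl\"ucker lines
of $E(\pm t_j)$ have generators $\pi_j^\pm$ which converge to $\pi(\pm\tau)$.
By the choice of $w_0$ they have no components of weight less than $w_0$.
Consequently
$$t_j^{w_0}S_{t_j}\pi_j^\pm\longrightarrow\pi_0(\pm\tau).$$
These limits are non--zero and decomposable. They are therefore Pl\"ucker
vectors of subspaces $E^\pm$, and (ii) holds. Their Hermitian product is the
determinant of the pairing between bases of $E^+$ and $E^-$. It does not
vanish by step~1, which proves (iii).
\end{proof}

\section{The Fermi variety at infinity}\label{infinity}

\subsection{The decomposition of a solution}

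Let $t_j$ be the sequence of Proposition~\ref{recurrence}. In this section
$C$ denotes constants which depend neither on $j$ nor on the solution.

\begin{Lemma}\label{decomposition}
Let $t=t_j$, and let $u$ be a solution of \eqref{equation} with multiplier
$\chi e^{t\nu}$. Then $U=e^{-t\re f}|u|$ is a continuous function on $X$.
Moreover,
\begin{equation}\label{du}
du=e^{tf+\psi}\alpha+\overline{e^{tf-\psi}\beta}+e^{t\re f}R,
\end{equation}
where $\alpha\in\Omega(\chi_t)$, $\beta\in\Omega(\bar\chi_{-t})$, and $R$ is
a one--form with multiplier $\chi$ and $\|R\|_q\leq C\|U\|_\infty$.
\end{Lemma}

\begin{proof}
{\bf 1.} In a chart the equation reads
$$\Delta u=\dv(iAu)+iA\cdot(\nabla u-iAu)+uV.$$
The function $u$ is locally in every $L^r$ with $r<\infty$. So the first term
belongs locally to $W^{-1,r}$ for all $r<q$. The second term belongs locally
to $L^r$ with $1/r=1/2+1/q$, and therefore to $W^{-1,q}$. The third term
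belongs locally to $W^{-1,q}$ by Lemma~\ref{trace}. Hence
$u\in W^{1,r}_{\rm loc}$ for some $r>2$, and $u$ is continuous.

\smallskip\noindent
{\bf 2.} We define
$$P=e^{-tf-\psi}(du-iAu)^{1,0},\qquad
Q=e^{-tf+\psi}(d\bar u+iA\bar u)^{1,0}.$$
These forms have the unitary multipliers $\chi_t$ and $\bar\chi_{-t}$, and
\begin{equation}\label{PQ}
du=e^{tf+\psi}P+\overline{e^{tf-\psi}Q}+iAu.
\end{equation}
Let $\nabla_z$ and $\nabla_{\bar z}$ be the components of $d-iA$ in a chart,
and let $B$ be the measure $dA$. In the sense of distributions
$$4\nabla_{\bar z}\nabla_zu=(\nabla-iA)^2u-uB=u(V-B).$$
Due to \eqref{gauge} we have
$\nabla_{\bar z}=e^{\psi}\partial_{\bar z}e^{-\psi}$. The product rule used
here follows by approximating $\psi$ in $W^{1,q}$ by smooth functions. For
$\bar u$ the signs of $A$, $B$ and $\psi$ are reversed. Since $f$ is
holomorphic, the coefficients of $P$ and $Q$ satisfy
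$$4\partial_{\bar z}P=e^{-tf-\psi}u\,(V-B),\qquad
4\partial_{\bar z}Q=e^{-tf+\psi}\bar u\,(\bar V+B).$$
Both measures are dominated by $C\|U\|_\infty(|V|+|B|)$. By
Lemma~\ref{trace} their norms in $W^{-1,q}$ are at most $C\|U\|_\infty$.

\smallskip\noindent
{\bf 3.} By Proposition~\ref{recurrence}~(i) the multipliers stay in a
compact set of non--trivial characters. So Lemma~\ref{bundle}~(ii) yields
$P=\alpha+P_1$ and $Q=\beta+Q_1$ with holomorphic $\alpha$, $\beta$ and
$\|P_1\|_q+\|Q_1\|_q\leq C\|U\|_\infty$. We insert this into \eqref{PQ}. Since
$A\in L^q$, the terms with $P_1$, $Q_1$ and $A$ together form the remainder
in \eqref{du}.
\end{proof}

We argue by contradiction. Suppose that for every $j$ there is a
non--trivial solution $u_j$ with multiplier $\chi e^{t_j\nu}$. Let $U_j$,
$\alpha_j$, $\beta_j$ and $R_j$ be given by the lemma, and put
$$x^j=S_{t_j}\jmath_{t_j}\alpha_j,\qquad y^j=S_{t_j}\jmath_{t_j}\beta_j.$$
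We multiply $u_j$, $\alpha_j$, $\beta_j$ and $R_j$ by a positive constant,
such that
\begin{equation}\label{normalization}
\max\big\{\|U_j\|_\infty,\ |x^j|,\ |y^j|\big\}=1.
\end{equation}
After passing to a subsequence, $x^j\to x$ and $y^j\to y$.

By Lemma~\ref{bundle}~(iii) the jet is injective on $\Omega(\rho)$. This holds
uniformly on compact sets of non--trivial characters, so
$\|\alpha_j\|_\infty\leq C|\jmath_{t_j}\alpha_j|$. The same is true for
$\beta_j$. All exponents $b/n_l$ in $S_t$ are smaller than one. Hence
\eqref{normalization} implies
\begin{equation}\label{sublinear}
t_j^{-1}\big(\|\alpha_j\|_\infty+\|\beta_j\|_\infty\big)\longrightarrow0.
\end{equation}

\subsection{Blowing up}

Let $o\in\tilde X$ be either one of the points $p_l$ or a point at which
$\omega$ does not vanish. We use a coordinate $z$ with $f=f(o)+z^n$. In the
first case $n=n_l$, and we write $x_b$, $y_b$ for $x_{l,b}$, $y_{l,b}$. In
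the second case $n=1$, and all sums over $1\leq b\leq n-1$ are empty.

\begin{Lemma}\label{blow up}
A subsequence of the functions
$v_j(\zeta)=e^{-t_j\re f(o)}u_j(t_j^{-1/n}\zeta)$ converges locally uniformly
on $\C$. The limit $v$ satisfies $|v(\zeta)|\leq e^{\re\zeta^n}$ and
\begin{equation}\label{model}
dv=e^{\zeta^n+\psi(o)}\sum_{b=1}^{n-1}x_b\zeta^{b-1}d\zeta
+\overline{e^{\zeta^n-\psi(o)}\sum_{b=1}^{n-1}y_b\zeta^{b-1}d\zeta}.
\end{equation}
\end{Lemma}

\begin{proof}
We have $|v_j|=e^{\re\zeta^n}U_j\leq e^{\re\zeta^n}$. Put $r_j=t_j^{-1/n}$.
In the coordinate $\zeta$ the first term of \eqref{du} contributes to $dv_j$
the form
$$e^{\zeta^n+\psi(r_j\zeta)}\,e^{it_j\im f(o)}\alpha_j.$$
The Taylor coefficients of $e^{it_j\im f(o)}\alpha_j$ with respect to $\zeta$
of index $b\leq n-1$ are the numbers $x^j_b$. By Cauchy's estimates the rest
of the Taylor series is bounded on each compact set by a multiple of
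$r_j^n\|\alpha_j\|_\infty$. This tends to zero by \eqref{sublinear}. The
second term of \eqref{du} is treated in the same way. On each compact set
the $L^q$--norm of the third term is bounded by a multiple of
$r_j^{1-2/q}\|R_j\|_q$, which tends to zero.

So $dv_j$ converges in $L^q_{\rm loc}$ to the right hand side of
\eqref{model}. Since $q>2$, Morrey's inequality gives a locally uniformly
convergent subsequence.
\end{proof}

\begin{Matching}\label{matching}
For all $(l,b)$ we have $y_{l,n_l-b}=n_l\,c_{l,b}\,\bar x_{l,b}$.
\end{Matching}

\begin{proof}
We apply Lemma~\ref{blow up} at $o=p_l$. Let $\epsilon$ be any of the $n$
roots of $\epsilon^n=-1$. Along the ray $\zeta=r\epsilon$ the function $v$
tends to zero, and
$$\int_0^\infty e^{-r^n}r^{b-1}dr=\frac{\Gamma(b/n)}{n}.$$
Hence the integration of \eqref{model} along this ray gives
$$-n\,v(0)=\sum_{b=1}^{n-1}\Gamma(b/n)\Big(e^{\psi(o)}x_b\,\epsilon^b
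+\overline{e^{-\psi(o)}y_b}\;\epsilon^{-b}\Big).$$
Since $\epsilon^{-b}=-\epsilon^{n-b}$, this may be written as
$$n\,v(0)+\sum_{b=1}^{n-1}\Big(\Gamma(b/n)\,e^{\psi(o)}x_b
-\Gamma(1-b/n)\,\overline{e^{-\psi(o)}y_{n-b}}\Big)\epsilon^b=0.$$
A polynomial of degree at most $n-1$ with $n$ different roots is zero. The
vanishing of the coefficient of $\epsilon^b$ is the assertion.
\end{proof}

\begin{Corollary}\label{jets vanish}
The limits $x$ and $y$ are zero.
\end{Corollary}

\begin{proof}
We have $x^j\in S_{t_j}E(t_j)$, and therefore $x\in E^+$. By
Lemma~\ref{residue} the vector $y^j$ annihilates $S_{t_j}E(-t_j)$. In the
limit $\langle x',y\rangle=0$ for all $x'\in E^-$. By the
Matching condition~\ref{matching} we have $\langle x',y\rangle=(x',x)$. So $x$
is orthogonal to $E^-$, and Proposition~\ref{recurrence}~(iii) gives $x=0$.
Now the matching condition gives $y=0$.
\end{proof}

\begin{Lemma}\label{maximum}
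A subsequence of $\|U_j\|_\infty$ converges to zero.
\end{Lemma}

\begin{proof}
Let $o_j\in\tilde X$ be a point at which $U_j$ attains its maximum. After
deck transformations and passing to a subsequence, $o_j$ converges to a point
$o$ as in Lemma~\ref{blow up}. Let $z_j\to0$ be the coordinate of $o_j$. It
suffices to consider two cases.

\smallskip\noindent
{\bf 1. The sequence $t_j|z_j|^n$ is bounded.} By
Corollary~\ref{jets vanish} the limit $v$ of Lemma~\ref{blow up} is constant.
The bound $|v|\leq e^{\re\zeta^n}$ forces $v=0$. The points $t_j^{1/n}z_j$
stay in a compact set, and therefore $U_j(o_j)\to0$ along a subsequence.

\smallskip\noindent
{\bf 2. The sequence $t_j|z_j|^n$ tends to infinity.} Near $o_j$ we use the
coordinate $\zeta=t_j(f-f(o_j))$, that is
$$z=z_j\Big(1+\frac{\zeta}{t_jz_j^n}\Big)^{1/n}.$$
On each compact subset of $\C$ it is defined for large $j$. There
$z/z_j\to1$, and $|dz/d\zeta|$ is comparable with
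$$\ell_j=\frac{1}{t_j|z_j|^{n-1}}=\frac{|z_j|}{t_j|z_j|^n}\longrightarrow0.$$
The functions $v_j=e^{-t_j\re f(o_j)}u_j$ satisfy $|v_j|\leq e^{\re\zeta}$
and $|v_j(0)|=\|U_j\|_\infty$. On a compact set the coefficient of $\alpha_j$
with respect to $d\zeta$ is bounded by a multiple of
\begin{multline*}
\ell_j\Big(\sum_{b=1}^{n-1}|x^j_b|\,t_j^{b/n}|z_j|^{b-1}
+\|\alpha_j\|_\infty|z_j|^{n-1}\Big)\\
\leq\sum_{b=1}^{n-1}|x^j_b|\,\big(t_j|z_j|^n\big)^{b/n-1}
+t_j^{-1}\|\alpha_j\|_\infty.
\end{multline*}
This tends to zero by \eqref{normalization} and \eqref{sublinear}. The same
holds for $\beta_j$. The $L^q$--norm of $R_j$ in the new coordinate is
$O(\ell_j^{1-2/q})$. By \eqref{du} we conclude that $dv_j\to0$ in
$L^q_{\rm loc}$. So a subsequence of $v_j$ converges locally uniformly to a
constant. This constant is bounded by $e^{\re\zeta}$ on $\C$, and therefore
it is zero.
\end{proof}

\section{The proof of the main result}\label{conclusion}

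\begin{proof}[Proof of Theorem~\ref{core}]
Corollary~\ref{jets vanish} and Lemma~\ref{maximum} contradict the
normalization \eqref{normalization}. Hence for some $j$ there is no
non--trivial solution with multiplier $\chi e^{t_j\nu}$. As explained in
Section~\ref{normalizations}, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\lambda\in\R$, let $\chi_0$ be a unitary character of $G$, and let
$\nu:G\to\Z$ be the projection of Lemma~\ref{thomas}. We choose $X$, $V$, $A$
and $\phi$ as in Proposition~\ref{reduction}. The image of $\phi$ has finite
index, so $\nu\circ\phi\neq0$. By Theorem~\ref{core} there exists
$\kappa\in\C$, such that \eqref{equation} has no non--trivial solution with
multiplier $(\chi_0e^{i\kappa\nu})\circ\phi$. Hence
$\chi_0e^{i\kappa\nu}\notin\fermi_\lambda$, and Lemma~\ref{thomas} applies.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{planar} and~\ref{surfaces}]
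Corollary~\ref{surfaces} is the case $\partial M=\emptyset$, $\mu=0$, $A=0$
and $\varrho=1$. For Corollary~\ref{planar} we take $M=\bar\Omega/G$ and
$\hat M=\bar\Omega$. In the Dirichlet case $\Sigma=\partial M$ and
$\mu=V_0\,dx$. In the Robin case $\Sigma=\emptyset$ and
$\mu=V_0\,dx+\sigma\,ds$, where $ds$ is arc length on the boundary. These
measures are admissible by H\"older's inequality.

For variable $a$ we write $a=m^2a_0$ with $m>0$ and $\det a_0=1$. The
substitution $u=v/m$ and an integration by parts give
\begin{multline*}
\int_\Omega a\nabla u\cdot\nabla\bar u\,dx=
\int_\Omega\Big(a_0\nabla v\cdot\nabla\bar v
+\frac{\dv(a_0\nabla m)}{m}|v|^2\Big)dx\\
-\int_{\partial\Omega}\frac{n\cdot a_0\nabla m}{m}|v|^2ds.
\end{multline*}
So the operator is unitarily equivalent to one with
Coefficients~\ref{coefficients}, where $\metric=a_0^{-1}$ and
$\varrho=m^{-2}$.
\end{proof}

\begin{Remark}
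Theorem~\ref{main} extends to infinite groups $G$ which contain an abelian
subgroup $G_0$ of finite index. It suffices to replace $M$ by the compact
surface $\hat M/G_0$.
\end{Remark}

\end{document}
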